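\documentclass[11pt]{amsart}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,tikz-cd}
\usepackage[colorlinks=true]{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\UU}{\mathcal{U}}
\newcommand{\KK}{\mathbb{K}}
\newcommand{\BdR}{B_{\mathrm{dR}}}
\newcommand{\Bp}{B_{\mathrm{dR}}^{+}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\spe}{sp}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\HN}{HN}

\newtheorem{lem}{Lemma}[section]
\newtheorem{definition}[lem]{Definition}
\newtheorem{thm}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem*{defA}{Definition A}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{thmC}{Theorem C}
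\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\newtheorem*{rkS}{Remark}
\numberwithin{equation}{section}

\title[Subanalytic families of $p$-adic shtukas]{Subanalytic families of $p$-adic shtukas and uniform finiteness of reductions of Hecke orbits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
We prove that the special fiber of a Breuil--Kisin--Fargues module over $\mathbb{C}_p$ is a subanalytic function of its $\Bp$-lattice: on a $\Qp$-subanalytic family it takes finitely many values, each of them on a subanalytic set.

It follows that the lattices, Galois stable or not, in all de Rham representations of bounded dimension and weights over $p$-adic fields of bounded degree reduce to only finitely many $F$-crystals. This proves a uniform form, in arbitrary weight, of the conjecture of Kisin--Lam--Shankar--Srinivasan on reductions of Hecke orbits. We also show that the series counting isogenies with prescribed reduction is rational.
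\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}
Let $p$ be a prime, let $C=\mathbb{C}_p$, and let $k=\overline{\mathbb{F}}_p$ be its residue field. Let $G$ be a $p$-divisible group over the ring of integers of a finite extension $K$ of $\Qp$. The $p$-divisible groups over $\OO_C$ isogenous to $G$ form its \emph{Hecke orbit}. They are indexed by the lattices in $V_pG$, and their fields of definition usually have unbounded degree. Their special fibers lie in one isogeny class over $k$, which usually has moduli.

In \cite{KLSS21}, answering a question of Poonen, Kisin, Lam, Shankar and Srinivasan showed that the Hecke orbit of an abelian variety with supersingular reduction has finite reduction. They proved the same for $p$-divisible groups with $V_pG$ semisimple, and conjectured it for every $G$ \cite[Thm.~1.4, Thm.~1.5, Conj.~1.6]{KLSS21}. They deduced that only finitely many supersingular abelian varieties of a given dimension, and for $p\geq5$ only finitely many supersingular K3 surfaces, have CM lifts. Their argument treats one $G$ at a time: after an unramified twist, it bounds the residue field of the splitting field of $V_pG$ by a theorem of Sen and Serre. For ordinary abelian varieties over $\mathbb{F}_q((t))$ with supersingular reduction, an analogue is due to Bhatnagar \cite{Bha26}.

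The reduction map exists in every weight. By a theorem of Fargues \cite[Thm.~14.1.1]{SW20}, a finite free $\Z_p$-module $\Lambda$ together with a $\Bp$-lattice $\Xi\subset\Lambda\otimes\BdR$ is the same as a shtuka with one leg over $C$, and the same as a finite free Breuil--Kisin--Fargues module $M$. We write
\[
\red(\Lambda,\Xi):=M\otimes_{A_{\inf}}W(k)
\]
for the resulting $F$-crystal over $k$, taken up to isomorphism. This suggests a more general problem.

\textbf{Q}: Does the finiteness persist when $G$ varies over all groups defined over fields of bounded degree, and in higher weight? What do the fibers of $\red$ look like?

We answer this question in three steps.
\begin{enumerate}
\item We show that $\red$ is subanalytic on $\Qp$-subanalytic families of lattices $\Xi$.
\item We place all de Rham representations with bounded numerical data, together with all their lattices, in finitely many such families.
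\item We use $p$-adic integration to count the fibers of $\red$ on a Hecke orbit.
\end{enumerate}

\subsubsection*{Subanalytic families}
A subset of $\Qp^m$ is \emph{subanalytic} if it is definable, with parameters, in the field $\Qp$ expanded by the restricted analytic functions \cite{DvdD88}. A function is subanalytic if its graph is. For a $\Qp$-Banach space $\mathsf{E}$, let $\mathsf{E}\langle T_1,\dots,T_d\rangle$ be the space of power series whose coefficients lie in $\mathsf{E}$ and tend to $0$. Let $\xi$ be a uniformizer of $\Bp$.

\begin{defA}
Let $S$ be a subanalytic set.
\begin{enumerate}
\item A map $S\to\mathsf{E}$ is \emph{subanalytic} if, on each piece of a finite subanalytic partition of $S$, it has the form $s\mapsto c(s)P(\alpha(s))$. Here $P\in\mathsf{E}\langle T_1,\dots,T_d\rangle$, and $c$ and $\alpha$ are subanalytic with values in $\Qp$ and $\Z_p^d$.
\item A family $(\Xi_s)_{s\in S}$ of lattices in $\BdR^n$ is \emph{subanalytic} if there are $h,n'\geq1$ and a subanalytic map $Q:S\to M_{n\times n'}(\Bp/\xi^{2h})$ such that $\Xi_s$ is generated by $\xi^h(\Bp)^n$ and the columns of $\xi^{-h}Q(s)$.
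\end{enumerate}
\end{defA}

The set $S$ need not be compact. For example, if $(\Xi_s)$ is subanalytic, then so is the family $(g\Xi_s)$ of its Hecke translates, indexed by $S\times\GL_n(\Qp)$.

\begin{thmA}[\S\ref{subsec-proof-A}]
Let $(\Xi_s)_{s\in S}$ be a subanalytic family of lattices in $\BdR^n$. Then the map $s\mapsto\red(\Z_p^n,\Xi_s)$ has finite image, and its fibers are subanalytic.
\end{thmA}

\subsubsection*{Uniform finiteness}
For a de Rham representation $V$ of $\Gal_K$, put $\Xi_V:=D_{\mathrm{dR}}(V)\otimes_K\Bp\subset V\otimes\BdR$.

\begin{thmB}[\S\ref{subsec-de-rham}]
Let $n,h,d\geq1$. There is a finite set $\Sigma(p,n,h,d)$ of $F$-crystals over $k$ with the following property. If $[K:\Qp]\leq d$ and $V$ is an $n$-dimensional de Rham representation of $\Gal_K$ with Hodge--Tate weights in $[-h,h]$, then $\red(\Lambda,\Xi_V)\in\Sigma(p,n,h,d)$ for every $\Z_p$-lattice $\Lambda\subset V$.
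\end{thmB}

The lattice $\Lambda$ is not assumed to be Galois stable, and $V$ is not assumed to be semisimple.

\begin{corA}[\S\ref{subsec-geometric}]
Let $n,g,d\geq 1$, and let $K$ run over all extensions of $\Qp$ of degree at most $d$.
\begin{enumerate}
\item The union of the reductions of the Hecke orbits of all $p$-divisible groups of height $n$ over all the rings $\OO_K$ is a finite set.
\item Consider the principally polarized abelian schemes of dimension $g$ over $\OO_C$ whose generic fiber is isogenous to an abelian variety defined over some $K$. Their special fibers lie in finitely many central leaves, and only finitely many of these special fibers are supersingular.
\end{enumerate}
\end{corA}

The conjecture of \cite{KLSS21} is the assertion that each member of the union in (1) is finite.

\begin{corB}[\S\ref{subsec-geometric}]
Let $p\geq5$ and $d\geq1$. Consider the smooth proper K3 surfaces $\mathcal{X}$ over $\OO_{K'}$, for arbitrary finite $K'/\Qp$, such that $H^2_{\text{\'et}}(\mathcal{X}_C,\Qp)\cong H^2_{\text{\'et}}(Y_C,\Qp)$ as representations of an open subgroup of $\Gal_{\Qp}$, for some K3 surface $Y$ over an extension of degree at most $d$. Only finitely many K3 surfaces of Picard rank $22$ over $k$ occur as $\mathcal{X}_k$.
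\end{corB}

\begin{rkS}
The bound on the residue degree of $K$ is necessary. Every $p$-divisible group over $k$ descends to a finite field and lifts to its Witt ring, and there are infinitely many of height $4$. We do not know whether the bound on the ramification index is necessary. Our proof gives no estimate for the size of $\Sigma(p,n,h,d)$.
\end{rkS}

\subsubsection*{Counting isogenies}

\begin{thmC}[\S\ref{subsec-rational}]
Let $\Xi\subset\BdR^n$ be any lattice and let $D$ be an $F$-crystal over $k$. Let $a_j$ be the number of lattices $\Lambda\supset\Z_p^n$ of index $p^j$ with $\red(\Lambda,\Xi)\cong D$. Then $\sum_j a_jT^j\in\mathbb{Q}(T)$.

In particular, let $G$ and $\mathbb{X}$ be $p$-divisible groups over $\OO_C$ and $k$. The number of finite flat subgroups $H\subset G$ of order $p^j$ with $(G/H)_k\cong\mathbb{X}$ satisfies a linear recurrence for large $j$.
\end{thmC}

\subsubsection*{Degeneration and renormalization}
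To prove Theorem A, it suffices to show that $\red$ is eventually constant along every ultrafilter of subanalytic sets. Along an ultrafilter the shtukas converge, but the vector bundle of the limit on the Fargues--Fontaine curve may be more unstable than those of the family. We then write the bundles of the family as extensions of the semistable pieces of the limit, with extension classes tending to $0$. A large and variable power of Frobenius rescales these classes to a nonzero limit. This changes $\red$ only by a Frobenius twist, and it strictly lowers the Harder--Narasimhan polygon of the limit, so that we can argue by induction. For elliptic curves approaching the ordinary locus, the rescaling corresponds to dividing by higher canonical subgroups.

The space of extensions and its contraction are modeled on the charts $\mathcal{M}_b$ of Fargues and Scholze \cite[\S V.3]{FS21}. We need a version that is analytic over $\Qp$, which we construct with the inverse function theorem. Analytic maps between Banach spaces are also used in the study of Banach--Colmez spaces by Howe and Li \cite{HL26}. Our matrix factorizations are of the kind used by Kedlaya \cite{Ked05}. Lemma \ref{lem-tame}(2) adapts the use of Noetherianity in \cite{DvdD88}, and the passage from definability to rationality follows du Sautoy \cite{dS93}.

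\subsubsection*{Structure of the article}
Section \ref{sec-matrices} expresses $\red$ in terms of two matrices. Section \ref{sec-germs} treats subanalytic maps to Banach spaces, and Section \ref{sec-slice} constructs the analytic charts. Theorem A is proved in Section \ref{sec-renormalization}, and the other results in Section \ref{sec-applications}. The dependencies are as follows.
\[
\begin{tikzcd}[row sep=small]
\fbox{\S\ref{sec-matrices}}\arrow[r]\arrow[dr]&\fbox{\S\ref{sec-germs}}\arrow[r]&\fbox{\S\ref{sec-renormalization}}\arrow[r]&\fbox{\S\ref{sec-applications}}\\
&\fbox{\S\ref{sec-slice}}\arrow[ur]&&
\end{tikzcd}
\]

\subsubsection*{Notation and conventions}
Put $W=W(k)$ and $L=W[1/p]$, with Frobenius $\sigma$ and $p$-adic valuation $\ord$. An \emph{$F$-crystal} is a $W$-lattice in an isocrystal over $k$; it need not be stable under Frobenius. The valuation of a matrix is the minimum of the valuations of its entries. Harder--Narasimhan polygons are concave.

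All Banach spaces are over $\Qp$. Each is topologically isomorphic to some $c_0(J)$, and each closed subspace has a closed complement \cite[Prop.~10.1, Prop.~10.5]{Sch02}. Hence a continuous linear surjection has a continuous linear section, and a continuous linear injection with closed image has a continuous linear left inverse.

\section{Shtukas in terms of matrices}\label{sec-matrices}

\subsection{Period rings}
Let $F=C^\flat$, with its valuation $v$ normalized by $v(p^\flat)=2/3$, and choose $\varpi\in F$ with $v(\varpi)=1$. Put $A=A_{\inf}=W(\OO_F)$ and $B^b=A[1/p[\varpi]]$. For $r>0$, the Gauss valuation on $B^b$ is
\[
v_r\Big(\sum_i p^i[x_i]\Big)=\min_i\big(i+r\,v(x_i)\big).
\]
It is concave in $r$, and $v_r(\phi x)=v_{pr}(x)$. The symbol $v_p$ always means $v_r$ with $r=p$.

Let $\YY$ be the analytic locus of $\mathrm{Spa}\,A$. For an interval $I\subset[0,\infty]$, let $\YY_I$ be the part where $\log|[\varpi]|/\log|p|$ lies in $I$, and put $B_I=\OO(\YY_I)$ \cite[\S12.2]{SW20}. We use the four rings
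\[
B=B_{[1,p]},\qquad R=B_{[1,1]},\qquad R^-=B_{[0,1]},\qquad R^+=B_{[1,\infty]}.
\]
The rings $B$ and $R$ are the completions of $B^b$ for $\min(v_1,v_p)$ and for $v_1$. The rings $R^-$ and $R^+$ are the closures in $R$ of $A[1/[\varpi]]$ and of $A[1/p]$. Restriction and Frobenius give two continuous maps $\iota,\phi:B\to R$.

Take $\xi=p-[p^\flat]$. It vanishes only at a point of radius $3/2\in(1,p)$. Thus $B/\xi^h=\Bp/\xi^h$ for all $h$; we write $\theta:B\to C$ for the case $h=1$. Moreover, $\xi$ is a unit in $R^-$ and $\phi(\xi)$ is a unit in $R^+$.

The inclusion $k\subset\OO_F$ gives $L\subset R^+$. We write $x\mapsto\bar x$ for the projection $A[1/p]\to L$.

\begin{lem}\label{lem-plus}
The projection extends continuously to $R^+\to L$. For $x\in R^+$ we have $\ord(\bar x)\geq v_1(x)$, $\phi(x)\in R^+$ and $v_1(\phi x)\geq v_1(x)$. Moreover, $\phi^i(x)-\sigma^i(\bar x)\to0$ as $i\to\infty$.
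\end{lem}
\begin{proof}
The inequalities are clear on $A[1/p]$ and extend by continuity. They also reduce the last assertion to the case $x\in A[1/p]$. Then all Teichm\"uller coefficients of $x-\bar x$ have positive valuation, so $v_r(x-\bar x)\to\infty$ as $r\to\infty$.
\end{proof}

\subsection{Factorization}
For an integer $t\geq1$, put
\[
U_t=\{w\in M_n(R): v_1(w-1)\geq t\},\qquad U_t^{\pm}=U_t\cap M_n(R^{\pm}).
\]
These are groups, $U_t$ is open and normal in $U_1$, and $\phi(U_t^+)\subset U_t^+$.

\begin{lem}\label{lem-tau}
There is a map $\tau:U_1\to U_1^+$ such that $\tau(1)=1$, $\tau(w)^{-1}w\in U_1^-$, and, for every $t$, the class of $\tau(w)$ modulo $U_t$ depends only on the class of $w$ modulo $U_t$.
\end{lem}
\begin{proof}
Every class in $U_t/U_{t+1}$ contains an element $1+x$ with $x\in M_n(B^b)$. Let $x_-$ be the sum of the Teichm\"uller terms $p^i[x_i]$ with $i\geq0$, and let $x_+$ be the sum of the others. In the latter terms $v(x_i)>0$, because $v_1(x)>0$. Hence $1+x_\pm\in U_t^\pm$, and $(1+x_+)(1+x_-)$ lies in the given class. Fix one such pair for each class, taking $(1,1)$ for the trivial class.

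For $w\in U_1$, we construct pairs $(w_+,w_-)\in U_1^+\times U_1^-$ with $w\equiv w_+w_-\bmod U_t$ that depend only on $wU_t$. For $t=1$ take $(1,1)$. To pass from $t$ to $t+1$, let $(y_+,y_-)$ be the pair fixed for the class of $w_+^{-1}ww_-^{-1}$ in $U_t/U_{t+1}$, and replace $(w_+,w_-)$ by $(w_+y_+,y_-w_-)$. Both components converge. Let $\tau(w)$ be the limit of the first.
\end{proof}

By a theorem of Kedlaya \cite[Thm.~14.2.1]{SW20}, finite free $A$-modules are equivalent to vector bundles on $\YY$. Apply this to the bundle glued from trivial bundles on $\YY_{[0,1]}$ and $\YY_{[1,\infty]}$ by a matrix $f\in\GL_n(R)$. We get $f=f_+f_-$ with $f_\pm\in\GL_n(R^\pm)$, and $f_+$ is unique up to right multiplication by $\GL_n(A)$. The lattice
\[
\spe(f):=\bar f_+W^n\subset L^n
\]
is therefore well defined, and
\begin{equation}\label{eq-sp}
\spe(g_+fg_-)=\bar g_+\spe(f)\qquad\text{for } g_\pm\in\GL_n(R^\pm).
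\end{equation}
By Lemmas \ref{lem-plus} and \ref{lem-tau}, $\spe$ is constant on $f_+U_1f_-$. So $\spe$ is \emph{locally constant}.

\subsection{Framed bundles}\label{subsec-framed}
The Fargues--Fontaine curve $X$ is obtained from $\YY_{[1,p]}$ by identifying its two boundary circles through $\phi$, and $B$ is a principal ideal domain. So every vector bundle of rank $n$ on $X$ is the bundle $\EE(a)$ given by a gluing matrix $a\in\GL_n(R)$. Its cohomology is that of
\[
B^n\longrightarrow R^n,\qquad x\mapsto\iota(x)-a\phi(x).
\]
An isomorphism $\EE(a')\to\EE(a)$ is a matrix $g\in\GL_n(B)$ with $a'=\iota(g)^{-1}a\phi(g)$. See \cite[\S II.1, \S II.2]{FS21}. We need the following results of Fargues and Fontaine \cite[Prop.~4.1.3, \S8.2]{FF18}.
\begin{itemize}
\item Every bundle is isomorphic to $\EE(b)$ for some $b\in\GL_n(L)$.
\item If $(L^n,b\sigma)$ is isoclinic of slope $\lambda$, then $\EE(b)$ is semistable of slope $-\lambda$. If $\lambda\leq0$, then $H^1(X,\EE(b))=0$.
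\item The eigenspaces $B_{(0,\infty)}^{\phi^e=p^d}$ lie in $R^+$. By the Dieudonn\'e--Manin theorem, every isomorphism $\EE(b')\to\EE(b)$ with $b,b'\in\GL_n(L)$ therefore lies in $\GL_n(R^+)$.
\end{itemize}

\begin{definition}
A \textbf{framed bundle} is a pair $(a,f)\in\GL_n(R)^2$. For $g\in\GL_n(B)$, put
\[
(a,f)^g=\big(\iota(g)^{-1}a\phi(g),\ \iota(g)^{-1}f\big).
\]
Choose $g$ such that $(a,f)^g=(b,f')$ with $b\in\GL_n(L)$. We define $\red(a,f)$ to be the isomorphism class of the $F$-crystal $\spe(f')\subset(L^n,b\sigma)$.
\end{definition}

Two choices of $g$ differ by an element of $\GL_n(R^+)$, and by \eqref{eq-sp} its image in $\GL_n(L)$ identifies the two $F$-crystals. Thus $\red(a,f)$ is well defined. It does not change when $(a,f)$ is replaced by $(a,f)^g$, or when $f$ is multiplied on the right by an element of $\GL_n(R^-)$.

\begin{lem}\label{lem-shift}
For $a\in\GL_n(R)$ and $\beta\in\GL_n(B)$, we have $\red(a,a\phi(\beta))=\sigma^*\red(a,\iota(\beta))$.
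\end{lem}
\begin{proof}
The assertion is compatible with the action of $g\in\GL_n(B)$, if we replace $\beta$ by $g^{-1}\beta$. So we may assume $a=b\in\GL_n(L)$. Write $\iota(\beta)=f_+f_-$. The matrix $f_-$ on $\YY_{[0,1]}$ and the matrix $f_+^{-1}\beta$ on $\YY_{[1,p]}$ glue to some $\tilde f\in\GL_n(B_{[0,p]})$. Then $\phi(\beta)=\phi(f_+)\phi(\tilde f)$ with $\phi(\tilde f)\in\GL_n(R^-)$. Hence $\spe(b\phi(\beta))=b\sigma(\spe(\iota\beta))$, which is isomorphic to $\sigma^*\spe(\iota\beta)$ as an $F$-crystal.
\end{proof}

\begin{lem}\label{lem-periodic}
For every $F$-crystal $D$ over $k$, there is $m\geq1$ with $\sigma^{m*}D\cong D$.
\end{lem}
\begin{proof}
Realize $D$ as a lattice in $(L^n,b\sigma)$ with $b\in\GL_n(\Qp)$. Since $k$ is a union of finite fields, the lattice is stable under some $\sigma^m$.
\end{proof}

\subsection{Comparison with Breuil--Kisin--Fargues modules}

\begin{prop}\label{prop-comparison}
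Let $P\in\GL_n(B[1/\xi])$ and $\Xi=P(\Bp)^n$. Then
\[
\red(\Z_p^n,\Xi)=\red\big(\iota(P)^{-1}\phi(P),\ \iota(P)^{-1}\big).
\]
\end{prop}
\begin{proof}
Let $M$ be the module attached to $(\Z_p^n,\Xi)$. Put $\mu=[\epsilon]-1$, where $\epsilon$ is a compatible system of primitive $p$-power roots of unity. By \cite[Lem.~4.26, Thm.~4.28]{BMS18}, there is a $\phi$-equivariant identification $M[1/\mu]=A[1/\mu]^n$ under which $M\otimes\Bp=\Xi$. Let the columns of $Z\in\GL_n(A[1/\mu])$ be a basis of $M$. The Frobenius matrix of $M$ is
\[
\Phi=Z^{-1}\phi(Z)\in\GL_n(A[1/\phi(\xi)])\subset\GL_n(R^+).
\]

The zeros of $\mu$ on $\YY_{[0,\infty)}$ are those of the $\phi^{-i}(\xi)$ with $i\geq0$, which have radii $3p^i/2$. So $\mu$ is a unit in $R^-$ and $\mu/\xi$ is a unit in $B$. It follows that $Z\in\GL_n(R^-)$ and that
\[
P^{-1}Z\in\GL_n(B[1/\xi])\cap\GL_n(\Bp)=\GL_n(B).
\]
Acting by $P^{-1}Z$, we see that the right-hand side of the proposition is $\red(\Phi,Z^{-1})=\red(\Phi,1)$.

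By \cite[Lem.~4.27]{BMS18}, there is $g\in\GL_n(B^+_{\mathrm{crys}})\subset\GL_n(B_{[p,\infty]})$ with $g^{-1}\Phi\phi(g)=\bar\Phi$ and $\bar g=1$. The equation $g=\Phi\phi(g)\bar\Phi^{-1}$ shows that $g\in\GL_n(R^+)$. Hence $\red(\Phi,1)=\red(\bar\Phi,g^{-1})$ is the class of $(W^n,\bar\Phi\sigma)=M\otimes_AW$.
\end{proof}

\section{Subanalytic maps to Banach spaces}\label{sec-germs}

\subsection{Germs}
Let $S$ be a subanalytic set, and let $\UU$ be an ultrafilter in the Boolean algebra of its subanalytic subsets. A statement holds \emph{almost everywhere} (a.e.) if it holds on a member of $\UU$. A \emph{germ} is an arbitrary map defined a.e., up to equality a.e. Limits are taken along $\UU$.

\begin{lem}\label{lem-compact}
If a collection of subanalytic subsets of $S$ contains a member of every ultrafilter, then finitely many sets of the collection cover $S$.
\end{lem}
\begin{proof}
Otherwise the complements have the finite intersection property, and lie in one ultrafilter.
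\end{proof}

The germs of subanalytic functions $S\to\Qp$ form a field $\KK$. Those with values in $\Z_p$ form a valuation ring $\KK^\circ$. An element of $\KK^\circ$ is a.e.\ constant modulo each power of $p$, so it has a limit in $\Z_p$.

\begin{lem}\label{lem-scalars}
Let $\gamma\in\KK^\times$, and write $\gamma=p^{\ord\gamma}\eta$.
\begin{enumerate}
\item The germ $\ord\gamma$ converges in $\widehat{\Z}$, and $\eta$ converges in $\Z_p^\times$.
\item For each $d\geq1$, we have $\gamma\in\Qp^\times\cdot(\KK^\times)^d$.
\end{enumerate}
\end{lem}
\begin{proof}
Every open subgroup of finite index in $\Qp^\times$ is a finite union of cosets of some $(\Qp^\times)^d$. It is therefore subanalytic, and $\gamma$ lies a.e.\ in one of its cosets. This gives (1). It also shows that a constant multiple of $\gamma$ takes its values a.e.\ in $(\Qp^\times)^d$. The $d$-th roots of a number have distinct classes in the finite group $\Qp^\times/p^{\Z}(1+p^2\Z_p)$, so a root can be chosen definably.
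\end{proof}

\begin{definition}
A germ with values in a Banach space $\mathsf{E}$ is \textbf{analytic} if it equals $P(\alpha)$ for some $P\in\mathsf{E}\langle T_1,\dots,T_d\rangle$ and $\alpha\in(\KK^\circ)^d$. It is \textbf{tame} if it is the product of an element of $\KK$ and an analytic germ.
\end{definition}

Analytic germs converge. By Lemma \ref{lem-compact}, a map is subanalytic in the sense of Definition A if and only if its germ at every ultrafilter is tame. We call a map $\Theta$ between Banach spaces \emph{analytic at $x_0$} if $\Theta(x_0+x)=\sum_{j\geq0}\Theta_j(x,\dots,x)$ for small $x$, where the $\Theta_j$ are continuous $j$-linear maps whose norms grow at most exponentially.

\begin{lem}\label{lem-tame}\leavevmode
\begin{enumerate}
\item Analytic germs form a $\KK^\circ[1/p]$-module, and tame germs form a $\KK$-vector space. Both classes are preserved by continuous linear and bilinear maps.
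\item A nonzero tame germ has the form $c\,y$, where $c\in\KK^\times$ and $y$ is analytic with $\lim y\neq0$.
\item If $x$ is an analytic germ and $\Theta$ is analytic at $\lim x$, then $\Theta(x)$ is an analytic germ.
\end{enumerate}
In particular, the tame germs with values in $C$ form a field.
\end{lem}
\begin{proof}
(1) For analytic germs, juxtapose the variables. For tame germs, note that $cx+c'x'=c(x+(c'/c)x')$ if $c\neq0$ and $c'/c\in\KK^\circ$.

(2) We may assume that the germ is $P(\alpha)$ and that $\mathsf{E}=c_0(J)$, with basis $(e_j)$. Write $P=\sum_jP_je_j$, where $P_j\in\Qp\langle T\rangle$ tends to $0$. The Tate algebra is Noetherian and its ideals are closed. So the ideal generated by all $P_j$ is generated by those with $j$ in a finite set $J_0$. By the open mapping theorem, we can write
\[
P_j=\sum_{i\in J_0}Q_{ji}P_i\qquad\text{with } Q_{ji}\to0 \text{ as } j\to\infty,
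\]
and we may take $Q_{ji}=\delta_{ji}$ for $j\in J_0$. Put $Q_i=\sum_jQ_{ji}e_j\in\mathsf{E}\langle T\rangle$, so that $P=\sum_{i\in J_0}P_iQ_i$.

The $P_i(\alpha)\in\KK$ are not all zero. Choose $i_0\in J_0$ such that $c=P_{i_0}(\alpha)$ is nonzero and all $P_i(\alpha)/c$ lie in $\KK^\circ$. Then $y=\sum_i(P_i(\alpha)/c)\,Q_i(\alpha)$ is analytic, and its $i_0$-th coordinate is $1$.

(3) Let $x=P(\alpha)$, $\alpha_0=\lim\alpha$ and $x_0=P(\alpha_0)$. For each $j$ we have $\alpha=\alpha_0+p^j\alpha'$ with $\alpha'\in(\KK^\circ)^d$. The Gauss norm of $P(\alpha_0+p^jT)-x_0$ tends to $0$ as $j\to\infty$. For large $j$, we can therefore substitute this series into that of $\Theta$.

The last assertion follows from (2), and from (3) applied to inversion.
\end{proof}

\subsection{Bases of lattices}

\begin{prop}\label{prop-basis}
Let $(\Xi_s)_{s\in S}$ be a subanalytic family, and let $h$ be as in Definition A. There are an integer $d\geq0$ and an analytic germ $P_0$ with values in $M_n(B)$ such that $\det P_0=\xi^d$ and $\Xi=\xi^{-h}P_0(\Bp)^n$ a.e.
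\end{prop}
\begin{proof}
Lift the matrix of Definition A by a continuous linear section of $B\to B/\xi^{2h}$, and append the columns of $\xi^{2h}\cdot1_n$. We obtain a tame matrix $Q$ over $B$ whose columns generate $\xi^h\Xi\subset(\Bp)^n$. The colength of this lattice is at most $2hn$. We argue by induction on an integer that bounds the colength a.e.

Consider $\theta(Q)$ as a matrix over the field of tame germs with values in $C$. If it has rank $n$, then the lattice is a.e.\ $(\Bp)^n$, and we take $P_0=1$. Otherwise there is a nonzero tame row vector $w$ with $w\,\theta(Q)=0$. By Lemma \ref{lem-tame}(2) and (3), we may rescale $w$ so that it is analytic and some coordinate $w_i$ is $1$. Lift it, by a continuous linear section of $\theta$, to an analytic row vector $\tilde w$ over $B$ with $\tilde w_i=1$.

Let $\Gamma$ be the identity matrix with its $i$-th row replaced by $\tilde w$. Then $\det\Gamma=1$, and the $i$-th row of $\Gamma Q$ is divisible by $\xi$. So
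\[
Q=\Gamma^{-1}\diag(1,\dots,\xi,\dots,1)\,Q'.
\]
Multiplication by $\xi$ on $B$ is injective with closed image, so it has a continuous linear left inverse. Hence $Q'$ is tame. The lattice it generates has colength smaller by one, and the induction hypothesis applies to it.
\end{proof}

\section{Analytic charts for vector bundles}\label{sec-slice}

\subsection{Setup}\label{subsec-standard}
We call $b\in\GL_n(\Qp)$ \emph{standard} if $b=\diag(b_1,\dots,b_q)$ and $b_j^e=p^{e\lambda_j}$, for an integer $e\geq1$ and numbers $\lambda_1>\dots>\lambda_q$ in $\frac1e\Z$. By the Dieudonn\'e--Manin theorem, every bundle on $X$ is isomorphic to $\EE(b)$ for a standard $b$. Fix such a matrix, and put
\[
\nu(x)=\diag(x^{e\lambda_1},\dots,x^{e\lambda_q}),\qquad d_{ij}=e(\lambda_i-\lambda_j).
\]
The cocharacter $\nu$ commutes with $b$, and $\nu(p)=b^e$. Write $M_n=\bigoplus_{i,j}\mathfrak{g}_{ij}$ for the block decomposition. Conjugation by $\nu(x)$ multiplies $\mathfrak{g}_{ij}$ by $x^{d_{ij}}$. Consider
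\[
\partial:M_n(B)\to M_n(R),\qquad\partial x=\iota(x)-b\phi(x)b^{-1}.
\]

\begin{lem}\label{lem-partial}
The map $\partial:\mathfrak{g}_{ij}(B)\to\mathfrak{g}_{ij}(R)$ is surjective if $i\geq j$. It is injective with closed image if $i<j$.
\end{lem}
\begin{proof}
The cokernel is $H^1(X,\EE(b_i)\otimes\EE(b_j)^\vee)$. This bundle is semistable of slope $\lambda_j-\lambda_i$, which gives the first assertion.

Let $i<j$ and $\lambda=\lambda_i-\lambda_j>0$. For $x\in\mathfrak{g}_{ij}(B^b)$, put
\[
\psi_x(r)=\min_{l\in\Z}\big(v_r(b^lxb^{-l})-l\lambda\big).
\]
The expression in parentheses has period $e$ in $l$. So $\psi_x(r)-v_r(x)$ is bounded independently of $x\neq0$ and $r$, and $\psi_x$ is concave and continuous. Also, $\psi_{b\phi(x)b^{-1}}(r)=\lambda+\psi_x(pr)$. We claim that
\begin{equation}\label{eq-no-cancellation}
\psi_{\partial x}(1)=\min\big(\psi_x(1),\ \lambda+\psi_x(p)\big).
\end{equation}
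If not, then $x\neq0$ and $\psi_{\partial x}(r)>\min(\psi_x(r),\lambda+\psi_x(pr))$ for all $r$ near $1$. By the ultrametric inequality, $\psi_x(r)=\lambda+\psi_x(pr)$ for these $r$. Put $\kappa(r)=\psi_x(r)-r\psi_x'(r)$, using the right derivative. Then $\kappa(1)=\lambda+\kappa(p)>\kappa(p)$. But $\kappa$ is nondecreasing, since $\psi_x$ is concave. This proves \eqref{eq-no-cancellation}.

Thus $v_1(\partial x)\leq\min(v_1(x),v_p(x))+O(1)$. This inequality extends to $\mathfrak{g}_{ij}(B)$ by density, and gives the second assertion.
\end{proof}

\subsection{The slice}
For $i<j$, choose a closed complement $\mathsf{Y}_{ij}$ of $\partial\mathfrak{g}_{ij}(B)$ in $\mathfrak{g}_{ij}(R)$. Put $\mathsf{Y}=\bigoplus_{i<j}\mathsf{Y}_{ij}$. This space is stable under conjugation by $\nu(\Qp^\times)$.

\begin{prop}\label{prop-slice}
Let $a$ be an analytic germ with values in $M_n(R)$ and $\lim a=b$. There are analytic germs $x$ and $y$, with values in $M_n(B)$ and $\mathsf{Y}$ and with limit $0$, such that
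\[
\iota(1+x)^{-1}\,a\,\phi(1+x)=(1+y)\,b.
\]
\end{prop}
\begin{proof}
Let $\mathsf{X}$ be a closed complement of $\ker\partial$ in $M_n(B)$. Consider the map
\[
\Psi(x,y)=\iota(1+x)\,(1+y)\,b\,\phi(1+x)^{-1}b^{-1}
\]
from a neighborhood of $0$ in $\mathsf{X}\oplus\mathsf{Y}$ to $M_n(R)$. It is analytic at $0$, and $\Psi(0)=1$. Its derivative is $(x,y)\mapsto\partial x+y$, which is a topological isomorphism by Lemma \ref{lem-partial} and the open mapping theorem.

By the inverse function theorem \cite[\S5.7]{Bou67}, $\Psi$ has a local inverse that is analytic at $1$. (After a linear change of coordinates and a rescaling, $\Psi-1$ is the identity plus terms of higher degree and norm at most $1$, and the formal inverse has the same form.) Put $(x,y)=\Psi^{-1}(ab^{-1})$, and apply Lemma \ref{lem-tame}(3).
\end{proof}

\begin{lem}[{cf.\ \cite[\S V.3]{FS21}}]\label{lem-drop}
Let $y\in\mathsf{Y}$ be nonzero. Then $\HN(\EE((1+y)b))$ lies on or below $\HN(\EE(b))$, has the same endpoints, and is not equal to it.
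\end{lem}
\begin{proof}
The bundle $\EE=\EE((1+y)b)$ has a filtration $\mathcal{F}_1\subset\dots\subset\mathcal{F}_q=\EE$ with graded pieces $\EE(b_j)$. These are semistable of increasing slopes $-\lambda_j$; let $n_j$ be their ranks. A subbundle $\mathcal{G}\subset\EE$ induces subsheaves of the $\EE(b_j)$ of ranks $r_j\leq n_j$, and
\[
\deg\mathcal{G}\leq-\sum_jr_j\lambda_j.
\]
This gives the inequality of polygons.

Suppose that the polygons are equal. Then $\EE$ has a subbundle $\mathcal{G}$ of rank $n_q$ and slope $-\lambda_q$. The displayed inequality forces $r_q=n_q$, and $\mathcal{G}\to\EE(b_q)$ is an isomorphism by comparison of degrees. So $\EE=\mathcal{F}_{q-1}\oplus\mathcal{G}$. Repeating the argument with $\mathcal{F}_{q-1}$, we find that the filtration splits. Hence there is a strictly block upper triangular $x\in M_n(B)$ with
\[
(1+y)\,b\,\phi(1+x)\,b^{-1}=\iota(1+x).
\]
Choose $i<j$ with $(x_{ij},y_{ij})\neq0$ and $j-i$ minimal. The $(i,j)$-block of the equation reads $y_{ij}=\partial x_{ij}$. By the choice of $\mathsf{Y}_{ij}$ and Lemma \ref{lem-partial}, both $y_{ij}$ and $x_{ij}$ vanish. This is a contradiction.
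\end{proof}

\section{Renormalization by Frobenius}\label{sec-renormalization}

\subsection{Constancy along an ultrafilter}
Fix $S$ and $\UU$ as in Section \ref{sec-germs}.

\begin{thm}\label{thm-germ}
Let $(a,f)$ be a germ of framed bundles that converges in $\GL_n(R)^2$. Assume that $a$ is analytic.
\begin{enumerate}
\item The class $\red(a,f)$ is a.e.\ constant.
\item There is a germ $g$ with values in $\GL_n(B)$ such that $g$ and $g^{-1}$ are tame and $\iota(g)^{-1}a\phi(g)$ is a.e.\ constant.
\end{enumerate}
\end{thm}

We ask only that $f$ converge, because the framing constructed in the proof need not be tame.

\begin{proof}
Only finitely many Harder--Narasimhan polygons lie below a given one and share its endpoints. So we may argue by induction on $\HN(\EE(\lim a))$.

\emph{Step 1: Moving into the slice.}
After acting by a constant element of $\GL_n(B)$, we may assume that $\lim a=b$ is standard. After acting by the germ $1+x$ of Proposition \ref{prop-slice}, we may assume that
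\[
a=ub,\qquad u=1+y,
\]
where $y$ is analytic with values in $\mathsf{Y}$ and $\lim y=0$. The germ $f$ still converges in $\GL_n(R)$. If $y=0$ a.e., then (2) is clear, and (1) holds because $\spe$ is locally constant. From now on, assume that the germ $y$ is nonzero.

Write $\lim f=c\,c_-$ with $c\in\GL_n(R^+)$ and $c_-\in\GL_n(R^-)$. Replacing $f$ by $fc_-^{-1}$, we may assume that $f=c\,w_0$ with $\lim w_0=1$.

By Lemma \ref{lem-plus}, the matrices $\phi^i(c)^{\pm1}$ with $i\geq0$ are bounded in $M_n(R)$. Also, $d_{ij}\geq1$ for $i<j$. So there is a constant $\Delta$ such that
\begin{equation}\label{eq-contraction}
v_1\big(\phi^i(c)^{-1}\,b^l\,x\,b^{-l}\,\phi^i(c)\big)\geq v_1(x)+\lfloor l/e\rfloor-\Delta
\end{equation}
for all $i,l\geq0$ and all strictly block upper triangular $x\in M_n(R)$.

\emph{Step 2: Rescaling the extension class.}
By Lemma \ref{lem-tame}(2), each nonzero block of $y$ has the form $\gamma_{ij}y^\circ_{ij}$, where $\gamma_{ij}\in\KK^\times$ and $y^\circ_{ij}$ is analytic with nonzero limit. Necessarily $\lim\gamma_{ij}=0$. Choose such a block $(i_0,j_0)$ for which $\ord(\gamma_{ij})/d_{ij}$ is a.e.\ minimal. By Lemma \ref{lem-scalars}(2), there is $\gamma\in\KK^\times$ such that $\gamma_{i_0j_0}\gamma^{-d_{i_0j_0}}$ is a nonzero constant. Then $\lim\gamma=0$, and every $\gamma_{ij}\gamma^{-d_{ij}}$ lies in $\KK^\circ[1/p]$. Therefore
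\[
y':=\nu(\gamma)^{-1}\,y\,\nu(\gamma)
\]
is analytic, and $\lim y'$ is a nonzero element of $\mathsf{Y}$. After dividing $\gamma$ by a large constant power of $p$, we may also assume that $v_1(y')\geq\Delta+1$ a.e.

Put $a'=(1+y')b$. By Lemma \ref{lem-drop}, the induction hypothesis applies to $a'$ with any convergent framing. Since $a'=\nu(\gamma)^{-1}a\,\nu(\gamma)$ and $\nu(\gamma)^{\pm1}$ is tame, this proves (2).

\emph{Step 3: Transporting the framing.}
Write $\gamma=p^{\ord\gamma}\eta$, and put $m=e\ord\gamma$, so that $\nu(\gamma)=b^m\nu(\eta)$. The integer $m$ depends on $s\in S$ and tends to $\infty$. By Lemma \ref{lem-scalars}(1), it converges in $\widehat\Z$, and $\eta$ converges in $\Z_p^\times$. For $0\leq i\leq m$, put
\[
c_i=b^i\phi^i(c)\in\GL_n(R^+),\qquad z_i=c_i^{-1}\,u\,c_i.
\]
Then
\begin{equation}\label{eq-z}
z_i-1=\phi^i(c)^{-1}\,b^{m-i}\,\nu(\eta)\,y'\,\nu(\eta)^{-1}\,b^{i-m}\,\phi^i(c).
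\end{equation}
By \eqref{eq-contraction}, on a single member of $\UU$ we have $w_0\in U_1$ and
\begin{equation}\label{eq-z-small}
z_i\in U_{1+\lfloor(m-i)/e\rfloor}\qquad\text{for all }0\leq i\leq m.
\end{equation}
On this set, define $w_1,\dots,w_m\in U_1$ by
\[
w_i=z_i\,\phi(\tau(w_{i-1})).
\]
The matrix $\beta=c_{i-1}\tau(w_{i-1})$ lies in $\GL_n(R^+)\subset\GL_n(B)$, and $c_{i-1}w_{i-1}\in\beta\,U_1^-$. Moreover,
\[
a\,\phi(\beta)=u\,c_i\,\phi(\tau(w_{i-1}))=c_iw_i.
\]
So Lemma \ref{lem-shift} gives $\red(a,c_iw_i)=\sigma^*\red(a,c_{i-1}w_{i-1})$. We apply this $m$ times and then act by $\nu(\gamma)\in\GL_n(\Qp)$. The result is
\begin{equation}\label{eq-renormalization}
\sigma^{m*}\red(a,f)=\red(a',f'),\qquad f':=\nu(\eta)^{-1}\phi^m(c)\,w_m.
\end{equation}

\emph{Step 4: The new framing converges.}
Fix $l\geq0$. Since $k$ is algebraic over $\mathbb{F}_p$, the action of $\sigma$ on $L$ extends to a continuous action of $\widehat\Z$. So $\sigma^{m-l}(\bar c)$ converges in $\GL_n(L)$. As $m\to\infty$, Lemma \ref{lem-plus} shows that $\phi^{m-l}(c)$ has the same limit. By \eqref{eq-z}, the germ $z_{m-l}$ converges as well.

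Now fix $t\geq1$. Almost everywhere, $m>et$ and $w_0\in U_t$. By \eqref{eq-z-small}, we have $z_i\in U_t$ for $i\leq m-et$. Since $\phi(\tau(U_t))\subset U_t$, it follows that $w_{m-et}\in U_t$.

By Lemma \ref{lem-tau} and the inclusion $\phi(U_t^+)\subset U_t^+$, the class of $w_i$ in $U_1/U_t$ is determined by those of $z_i$ and $w_{i-1}$. So the class of $w_m$ is determined by those of the finitely many germs $z_{m-l}$ with $0\leq l<et$. These germs converge, so their classes are a.e.\ constant. We have shown that, for every $t$, the germ $w_m$ is a.e.\ constant modulo $U_t$. Hence $w_m$ converges in $U_1$, and $f'$ converges in $\GL_n(R)$.

By the induction hypothesis, $\red(a',f')$ is a.e.\ equal to some fixed class $D$. By \eqref{eq-renormalization}, we have $\red(a,f)=(\sigma^*)^{-m}D$. By Lemma \ref{lem-periodic}, this depends only on $m$ modulo a fixed integer, and is therefore a.e.\ constant.
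\end{proof}

\subsection{Proof of Theorem A}\label{subsec-proof-A}
Let $\UU$ be an ultrafilter of subanalytic subsets of $S$. Let $P=\xi^{-h}P_0$ be given by Proposition \ref{prop-basis}. Then $P^{-1}=\xi^{h-d}\operatorname{adj}(P_0)$, and $\iota(\xi)$ and $\phi(\xi)$ are units in $R$. So the germs $\iota(P)^{\pm1}$ and $\phi(P)^{\pm1}$ are analytic, and Theorem \ref{thm-germ} applies to $(\iota(P)^{-1}\phi(P),\iota(P)^{-1})$. By Proposition \ref{prop-comparison}, $\red(\Z_p^n,\Xi_s)$ is constant on a member of $\UU$. By Lemma \ref{lem-compact}, $S$ is a finite union of subanalytic sets on each of which it is constant. \qed

\section{Uniform finiteness and rationality}\label{sec-applications}

\subsection{De Rham representations}\label{subsec-de-rham}
We first reduce to semistable representations of one Galois group.

\begin{lem}\label{lem-semistable}
Given $n$ and $d$, there is a finite extension $K_1$ of $\Qp$, containing all $K$ of degree at most $d$, over which all $n$-dimensional de Rham representations of the groups $\Gal_K$ become semistable.
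\end{lem}
\begin{proof}
A de Rham representation $V$ is potentially semistable \cite{Ber02}. By \cite{Fon94}, it gives a representation $\rho$ of the Weil group of $K$ in $\GL_n(L)$, with $\rho(I_K)$ finite, and $V$ is semistable over $K'$ if and only if $\rho(I_{K'})=1$.

Let $H$ be the image of wild inertia. The trace of an element of $H$ lies in $L$ and is a sum of $n$ roots of unity of $p$-power order, so it is an integer in $[-n,n]$. The virtual character $\prod_{j=-n}^{n-1}(\operatorname{tr}-j)$ of $H$ thus vanishes off the identity, where its value is $(2n)!$. So $|H|$ divides $(2n)!$.

By the Schur--Zassenhaus theorem, $\rho(I_K)=H\rtimes\langle x\rangle$, and all complements of $H$ are conjugate. Conjugation by a Frobenius element then shows that $x$ is conjugate in $\GL_n(L)$ to $x^{q_K}$, where $q_K$ is the size of the residue field. Considering eigenvalues, we see that the order of $x$ divides $q_K^{n!}-1$.

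Hence $|\rho(I_K)|$ is bounded in terms of $p$, $n$ and $d$. The closed subgroup generated by $\ker(\rho|_{I_K})$ and a Frobenius element has index $|\rho(I_K)|$, and $V$ is semistable over its fixed field. Finally, $\Qp$ has only finitely many extensions of bounded degree.
\end{proof}

\begin{prop}\label{prop-periods}
Fix $K$, $n$ and $h\geq1$. There are finitely many subanalytic families of lattices in $\BdR^n$ with the following property. For every $n$-dimensional semistable representation $V$ of $\Gal_K$ with weights in $[-h,h]$, the pair $(V,\Xi_V)$ is isomorphic to $(\Qp^n,\Xi)$ for a member $\Xi$ of one of the families.
\end{prop}
\begin{proof}
We may fix the jumps $k_1,\dots,k_n\in[-h,h]$ of the Hodge filtration. Let $K_0\subset K$ be the maximal unramified subfield. Let $S$ be the set of triples
\[
(b,N,\Omega)\in\GL_n(K_0)\times M_n(K_0)\times\GL_n(K)
\]
such that $p^hb$ is integral, $Nb=p\,b\,\sigma(N)$, and $D=(K_0^n,b\sigma,N)$ is weakly admissible when $\mathrm{Fil}^iD_K$ is spanned by the columns $\Omega_j$ with $k_j\geq i$. After a choice of $\Qp$-basis of $K$, these are first-order conditions on the field $\Qp$. So $S$ is subanalytic. Since $\ord\det b=\sum k_j$, the matrix $b$ stays in a compact subset of $\GL_n(K_0)$.

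By \cite{CF00}, each $s\in S$ defines a semistable representation $V_s$. Every $V$ with the given jumps occurs: the slopes of $D_{\mathrm{st}}(V)$ are at least $-h$, so it contains a lattice stable under $p^h\phi$.

Write $B_{\mathrm{st}}=B_{\mathrm{crys}}[\ell]$, where $\phi(\ell)=p\ell$, $N(\ell)=-1$, and $\ell$ maps to $\log([p^\flat]/p)\in\Bp$. Put
\[
\Xi'_s=\exp(-\ell N)\,\mathrm{Fil}^0(D_K\otimes_K\BdR)=\exp(-\ell N)\,\Omega\,\diag(\xi^{-k_1},\dots,\xi^{-k_n})\,(\Bp)^n.
\]
As $N$ is nilpotent, the matrix on the right is polynomial in $s$. So $(\Xi'_s)$ is a subanalytic family.

The map $x\mapsto\exp(\ell N)x$ identifies $D\otimes B_{\mathrm{crys}}$ with $(D\otimes B_{\mathrm{st}})^{N=0}$, compatibly with $\phi$. It therefore identifies $(D\otimes B_{\mathrm{crys}})^{\phi=1}\cap\Xi'_s$ with $V_s$. This intersection is the space of sections of the modification of $\EE(b)$ defined by $\Xi'_s$. By admissibility, this modification is the trivial bundle $V_s\otimes\OO_X$; see \cite[Ch.~10]{FF18}.

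Fix an ultrafilter $\UU$ of subanalytic subsets of $S$, and write $\Xi'=P(\Bp)^n$ with $P=\xi^{-h}P_0$ as in Proposition \ref{prop-basis}. The modification is $\EE(a)$, where $a=\iota(P)^{-1}b\,\phi(P)$. By the compactness noted above, the germ $b$ is analytic with invertible limit, and hence so is $a$. Apply Theorem \ref{thm-germ}(2) to $(a,1)$. Since $\EE(a)$ is trivial, we may multiply the resulting $g$ by a constant matrix and obtain
\[
\iota(g)^{-1}a\,\phi(g)=1\quad\text{a.e.}
\]
The columns of $\exp(\ell N)Pg$ then form a basis of $V_s\subset D\otimes\BdR$. In this basis, $\Xi_{V_s}=D\otimes\Bp$ is the lattice $g^{-1}P^{-1}(\Bp)^n$. This lattice contains $\xi^h(\Bp)^n$, and $g^{-1}P^{-1}$ is a power of $\xi$ times a tame matrix over $B$. So these lattices form a subanalytic family on a member of $\UU$. By Lemma \ref{lem-compact}, finitely many such members cover $S$.
\end{proof}

\begin{proof}[Proof of Theorem B]
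The lattice $\Xi_V$ does not change when $V$ is restricted to an open subgroup. By Lemma \ref{lem-semistable} and Proposition \ref{prop-periods}, we may therefore assume that $(V,\Xi_V)=(\Qp^n,\Xi_s)$, where $(\Xi_s)_{s\in S}$ is one fixed subanalytic family. Any lattice has the form $\Lambda=g^{-1}\Z_p^n$ with $g\in\GL_n(\Qp)$, and then $(\Lambda,\Xi_s)\cong(\Z_p^n,g\Xi_s)$. By Lemma \ref{lem-tame}(1), the family $(g\Xi_s)$ on $S\times\GL_n(\Qp)$ is subanalytic. Now apply Theorem A.
\end{proof}

\subsection{$p$-divisible groups, abelian varieties and K3 surfaces}\label{subsec-geometric}
For a $p$-divisible group $G$ over $\OO_C$, the Hodge--Tate filtration defines a lattice $\Xi_G$ between $T_pG\otimes\Bp$ and $\xi^{-1}T_pG\otimes\Bp$, functorially in quasi-isogenies. By \cite[Thm.~14.4.1, Thm.~17.5.2]{SW20}, $\red(T_pG,\Xi_G)$ is the Dieudonn\'e module of $G_k$, with the normalization used there. In particular, it determines $G_k$ and is determined by it. If $G$ comes from $\OO_K$, then $V_pG$ is crystalline with weights in $[-1,1]$, and $\Xi_G=\Xi_{V_pG}$.

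\begin{proof}[Proof of Corollary A]
If $G'$ is isogenous to $G_{\OO_C}$, then $(T_pG',\Xi_{G'})\cong(\Lambda,\Xi_{V_pG})$ for a lattice $\Lambda\subset V_pG$. So (1) follows from Theorem B.

In (2), the abelian variety over $K$ has potentially good reduction, and its Tate module is de Rham. The same argument shows that the $p$-divisible groups of the special fibers lie in a finite set. By \cite[Thm.~2.2, Thm.~3.3]{Oor04}, the principally polarized abelian varieties with a given $p$-divisible group form finitely many central leaves. The supersingular central leaves are finite sets. For both facts in this form, see \cite[\S3]{KLSS21}.
\end{proof}

\begin{proof}[Proof of Corollary B]
The crystalline cohomology of a K3 surface is torsion free. By \cite[Thm.~14.5, Thm.~14.6]{BMS18}, the $F$-crystal $H=H^2_{\mathrm{crys}}(\mathcal{X}_k/W)$ is therefore $\red(\Lambda,\Xi_V)$, where $\Lambda=H^2_{\text{\'et}}(\mathcal{X}_C,\Z_p)$ and $V=H^2_{\text{\'et}}(Y_C,\Qp)$. By Theorem B, we may fix its isomorphism class.

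Suppose that $\mathcal{X}_k$ has Picard rank $22$. By \cite[\S3]{Ogu79}, $T=H^{\phi=p}$ is a quadratic $\Z_p$-lattice of rank $22$ with $pT^\vee\subset T$ and $T\otimes W\subset H\subset T^\vee\otimes W$. There are finitely many such $T$ up to isometry. The lattice $H$ is stable under $(\phi/p)^m=1\otimes\sigma^m$ for some $m\geq1$, and $m$ depends only on the $F$-crystal. So $H/(T\otimes W)$ is one of the finitely many $\mathbb{F}_{p^m}$-rational subspaces of $(T^\vee/T)\otimes k$. This leaves finitely many possibilities for $H$ with its Frobenius and its pairing. For $p\geq5$, these data determine $\mathcal{X}_k$, by Ogus's Torelli theorem \cite{Ogu83}.
\end{proof}

\subsection{Proof of Theorem C}\label{subsec-rational}
By Theorem A, the set
\[
Z=\{g\in M_n(\Z_p):\ \det g\neq0,\ \red(\Z_p^n,g\Xi)\cong D\}
\]
is subanalytic. It is stable under left multiplication by $\GL_n(\Z_p)$. The map $g\mapsto g^{-1}\Z_p^n$ identifies $\GL_n(\Z_p)\backslash Z$ with the set of lattices to be counted, and the index of $\Z_p^n$ in $g^{-1}\Z_p^n$ is $|\det g|^{-1}$. For the additive Haar measure on $M_n(\Z_p)$, the coset $\GL_n(\Z_p)g$ has volume $\operatorname{vol}(\GL_n(\Z_p))\,|\det g|^n$. Hence, for real $z>n$,
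\[
\sum_{j\geq0}a_jp^{-jz}=\frac{1}{\operatorname{vol}(\GL_n(\Z_p))}\int_Z|\det g|^{z-n}\,dg.
\]
Denef and van den Dries \cite{DvdD88} proved that $\int_Z|P|^z$ is a rational function of $p^{-z}$ whenever $Z\subset\Z_p^m$ is subanalytic and $P$ is a restricted power series. This proves the first assertion; the coefficients of the rational function lie in $\mathbb{Q}$ because the $a_j$ do.

For the second assertion, the finite flat subgroups $H\subset G$ correspond bijectively to the lattices $\Lambda\supset T_pG$, through $\Lambda=T_p(G/H)$. Under this bijection $|H|=[\Lambda:T_pG]$ and $\Xi_{G/H}=\Xi_G$. Apply the first assertion with $\Xi=\Xi_G$ and with $D$ the Dieudonn\'e module of $\mathbb{X}$. \qed

\end{document}
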